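\documentclass{amsart}
\usepackage{amssymb}
\newtheorem*{refl}{Reflection Property}
\newtheorem*{cor}{Corollary}
\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\lk}{lk}

\title{The trefoil is the knot of least M\"obius energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The trefoil is shown to have strictly smaller minimum M\"obius energy than every other nontrivial knot, prime or composite. The exact energy threshold for knotting is therefore the minimum energy of the trefoil. A crossing estimate leaves three rivals, and these are eliminated without estimating their energies. Inverting some arcs of a curve in a sphere that touches it lowers the energy, and the Casson invariant forces one such inversion to leave the curve knotted.
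\end{abstract}

\maketitle

Let $\gamma$ be a closed rectifiable curve in $\R^3$, parametrized by arc length, and let $|s-t|$ denote distance in the parameter circle. O'Hara's energy \cite{O} of $\gamma$ is
\begin{equation}\label{energy}
E(\gamma)=\iint\left\{\frac1{|\gamma(s)-\gamma(t)|^2}-\frac1{|s-t|^2}\right\}ds\,dt .
\end{equation}
Write $e(K)$ for its infimum over the curves of knot type $K$. We do not distinguish a knot from its mirror image.

Bryson, Freedman, He and Wang \cite{BFHW} discovered that $E$ is M\"obius invariant. They deduced that round circles, of energy $4$, are its minima, and that a knot with crossing number $c$ has energy at least $2\pi c+4$. They also reported a trefoil of energy about $74$. Which knot is the first to appear as the energy rises? Their inequality leaves every knot of up to eleven crossings as a candidate. The computations in \cite{KK,KS} point to the trefoil, but we know of no earlier proof. For the cross energy of two-component links the corresponding question was answered by He \cite{H2}, and Agol, Marques and Neves \cite{AMN} later found the minimizing shape.

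Our answer rests on an operation that lowers energy. Let $\gamma$ be a smooth knot in $S^3=\R^3\cup\infty$. An \emph{empty ball} is an open round ball disjoint from $\gamma$, and its \emph{contacts} are the points of $\gamma$ on its boundary. A contact is \emph{nondegenerate} if the distance from $\gamma(t)$ to the ball has positive second derivative there. Cut $\gamma$ into arcs at two or more contacts of one empty ball, and invert some of the arcs, but not all, in the boundary sphere. We call the result a \emph{flip} of $\gamma$.

\begin{refl}
A flip of $\gamma$ is a simple closed $C^1$ curve. If the ball has only finitely many contacts, the flip has strictly less energy than $\gamma$.
\end{refl}

This observation is due to \cite{BFHW,FHW}, where it is applied to very small balls, which preserve the knot type, to prove regularity of minimizers. Here it is applied to large balls in order to change the knot type.

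\begin{theorem}\label{A}
If $K$ is a nontrivial knot other than the trefoil $3_1$, then
\[
e(K)>e(3_1).
\]
Moreover, there is a $\delta>0$ such that every rectifiable loop of energy less than $e(3_1)+\delta$ is an unknot or a trefoil.
\end{theorem}

Two topological facts produce a flip that is still knotted. Let $a_2$ be the Casson invariant, that is, the coefficient of $z^2$ in the Conway polynomial.

\begin{theorem}\label{B}
Let $\gamma$ be a smooth knot for which every contact of every empty ball is nondegenerate. If $\gamma$ is neither an unknot nor a trefoil, some empty ball has at least four contacts.
\end{theorem}

\begin{theorem}\label{C}
Let $\gamma$ be a smooth knot with $a_2(\gamma)\ne0$, cut at four contacts of an empty ball. At least one of the fourteen resulting flips is knotted.
\end{theorem}

Let $m$ be the infimum of $E$ over all knotted curves, and call a knotted curve of energy $m$ a \emph{ground state}. The next estimate keeps ground states away from the knots with $a_2=0$.

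\begin{theorem}\label{D}
If the knot type of a ground state has crossing number $c$, then
\[
m\ \ge\ 4+2\pi(\pi-2)+\frac{18\pi}{5}\,c .
\]
\end{theorem}

Composite knot types are not known to contain minimizers, and are conjectured not to \cite{KS}. The following substitute is enough.

\begin{theorem}\label{E}
Let $\gamma_n$ be knotted curves with $E(\gamma_n)\to m$. There is a ground state whose knot group is isomorphic to that of $\gamma_n$ for infinitely many $n$. In particular, ground states exist.
\end{theorem}

We obtain the optimal form of the unknotting criterion $E<6\pi+4$ of \cite{BFHW}.

\begin{cor}
Every rectifiable loop of energy less than $e(3_1)$ is unknotted. Knotted loops of energy exactly $e(3_1)$ exist. They are smooth trefoils, and no empty ball touches one of them in more than three points.
\end{cor}

We do not determine the number $e(3_1)$. The proof gives $45<e(3_1)<74.6$. The expected value is $74.41\ldots$, the energy of the critical torus knot of Kim and Kusner \cite{KK}.

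The following facts will be used without proof.
\begin{enumerate}
\item[(i)] $E$ is M\"obius invariant \cite{BFHW,FHW}. The proof holds in $\R^4$ as well, so by stereographic projection we may also compute \eqref{energy} on the unit sphere $S^3\subset\R^4$.
\item[(ii)] A curve of energy at most $M$ satisfies $|s-t|\le\Lambda|\gamma(s)-\gamma(t)|$, where $\Lambda$ depends only on $M$, and it is tame \cite[Lemma 1.2 and Theorem 4.1]{FHW}.
\item[(iii)] A local minimum of $E$ in the uniform topology is smooth \cite{FHW,H1,BRS}. If $P_s$ is the projection onto the plane normal to $\gamma'(s)$, then for every $s$
\begin{equation}\label{EL}
\mathrm{p.v.}\int\left\{\frac{2P_s(\gamma(t)-\gamma(s))}{|\gamma(t)-\gamma(s)|^2}-\gamma''(s)\right\}\frac{dt}{|\gamma(t)-\gamma(s)|^2}=0 .
\end{equation}
\item[(iv)] Connected sum of knots satisfies cancellation, and a sum with a nontrivial summand is nontrivial. A knot running once around a knotted solid torus is nontrivial. If the exterior of a nontrivial knot is Seifert fibered, the knot is a $(p,q)$ torus knot and the exceptional fibers have orders $p$ and $q$. The trefoil is determined by its group. For all of these see \cite{BZ}. Finally, a polygon with at most five edges is unknotted.
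\end{enumerate}

\begin{lemma}\label{contact}
A ground state is smooth, and every contact of every empty ball is nondegenerate. All of its flips are unknotted.
\end{lemma}

\begin{proof}
By (ii) and (iv), every curve of finite energy that is uniformly close to a ground state $\gamma$ is knotted. So (iii) applies. Since $\gamma$ lies on no sphere, we can move a given empty ball to the half-space $\{z<0\}$ while keeping $\gamma$ in $\R^3$. The height $z(t)$ of $\gamma(t)$ is then nonnegative. At a degenerate contact $z(s)=z'(s)=z''(s)=0$, and the vertical component of \eqref{EL} reads
\[
\int\frac{z(t)\,dt}{|\gamma(t)-\gamma(s)|^4}=0 .
\]
This makes $\gamma$ planar, which is absurd. (A similar identity is used for plane curves in \cite{MW}.) Nondegenerate contacts are isolated, so each flip has energy less than $m$ and must be unknotted.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A} and the Corollary]
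Consider the trefoil
\[
\tau(t)=\tfrac12\bigl(\sqrt3\,e^{2it},\,e^{3it}\bigr)\in S^3 .
\]
With $x=\cos u$ and $P(x)=x^2+\frac52x+\frac74$, we have $|\tau(t+u)-\tau(t)|^2=2(1-x)P(x)$ and $|\tau'|^2=P(1)$. Subtracting the energy integrand of the round circle gives
\[
E(\tau)-4=2\pi\int_0^{2\pi}\frac{P(1)-P(x)}{2(1-x)P(x)}\,du
=\pi\int_0^{2\pi}\frac{x+\frac72}{P(x)}\,du
=2\pi^2\sqrt{\frac{12+56\sqrt{21}}{21}} .
\]
The last step uses partial fractions and the fact that $1/(\zeta+\cos u)$ has mean $(\zeta^2-1)^{-1/2}$, for $\zeta=(5\pm i\sqrt3)/4$. Thus $m\le E(\tau)<74.6$.

Ground states exist by Theorem \ref{E}. Let $\gamma$ be one. For $c\ge6$ the right side in Theorem \ref{D} exceeds $79$. Hence $\gamma$ has type $3_1$, $4_1$, $5_1$ or $5_2$, and $a_2(\gamma)$ is $1$, $-1$, $3$ or $2$ respectively. By Theorem \ref{C} and Lemma \ref{contact}, no empty ball has four contacts. By Theorem \ref{B}, $\gamma$ is a trefoil. So $m=e(3_1)$, and the Corollary follows. Theorem \ref{D} with $c=3$ gives $m>45$.

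If there were no $\delta$ as stated, some sequence of knotted curves, none of them a trefoil, would have energies tending to $m$. By Theorem \ref{E} one of them would have the group of the trefoil, contrary to (iv).
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Suppose that $\gamma\subset S^3$ is knotted and that no empty ball has more than three contacts. We show that the knot exterior has a spine without vertices, and then argue as in Matveev's theory of spines \cite{M}.

For $u\in S^3\setminus\gamma$, the maxima of $t\mapsto\langle u,\gamma(t)\rangle$ are the contacts of the largest empty ball centered at $u$. Call them $t_1,\dots,t_k$, where $k\le3$. They are nondegenerate, so near $u$ the maximum value is the largest of $k$ smooth functions $h_1,\dots,h_k$. The gradient of $h_i-h_1$ at $u$ is $\gamma(t_i)-\gamma(t_1)$. These $k-1$ gradients are independent, because three points of a sphere are never collinear. Hence the set $\Sigma$ where $k\ge2$ is a compact polyhedron which is locally either a plane or three half-planes meeting along a line. The points of the second kind form finitely many \emph{triple circles}.

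By nondegeneracy no cut point of $\gamma$ is focal, so $\Sigma$ is the whole cut locus. Sliding along normal geodesics is a deformation retraction of $S^3\setminus\gamma$ onto $\Sigma$. A regular neighborhood $N$ of $\Sigma$ therefore has the homology of a circle, and its boundary is a single torus. Since $\pi_1N$ is not cyclic, Alexander's torus theorem shows that $N$ is the exterior of a nontrivial knot with the same group as $\gamma$. In particular $N$ is irreducible and has incompressible boundary.

Removing thin tubes around the triple circles cuts $\Sigma$ into compact surfaces, its \emph{faces}. No face is closed, since $H_2(N)=0$. The manifold $N$ is the union of the tubes and of interval bundles over the faces. As $N$ is orientable, going around a triple circle either fixes its three sheets or permutes them cyclically.

Suppose that a face $F$ is a disk, attached along the triple circle $C$. If the sheets at $C$ were permuted, $F$ would be the only face and $H_1(N)$ would be $\Z/3$. So they are fixed. Extend $F$ through $C$, between the other two sheets, until it reaches $\partial N$. The resulting disk cuts $N$ into a ball and a copy of $N$. The cut manifold is a regular neighborhood of the polyhedron in which the other two sheets are detached from $C$ and capped by separate copies of $F$. Thus the copy of $N$ has a spine of the same local form with fewer triple circles. Repeating this, we may assume that no face is a disk.

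The Euler characteristics of the faces are now nonpositive, and their sum is $\chi(N)=0$. So every face is an annulus or a M\"obius band. Fiber the tubes and the interval bundles by circles parallel to the boundaries of the faces. This is a Seifert fibration of $N$. It has an exceptional fiber of order $2$ for each M\"obius band, one of order $3$ for each triple circle with permuted sheets, and no others. By (iv), $N$ is the exterior of the $(2,3)$ torus knot, and $\gamma$ is a trefoil.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Let $\sigma$ be the inversion, and let $\alpha_1,\dots,\alpha_4$ be the four arcs in order. For $J\subset\{1,2,3,4\}$, let $\gamma_J$ be obtained by replacing $\alpha_i$ with $\sigma\alpha_i$ for each $i\in J$. Push $\gamma$ slightly off the sphere at any further contacts. This changes none of the knot types $\gamma_J$, and makes $\gamma\cup\sigma\gamma$ an embedded graph with four vertices and eight edges. Let $C_i$ be the cycle $\alpha_i-\sigma\alpha_i$. Then
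\begin{equation}\label{TY}
\sum_J(-1)^{|J|}a_2(\gamma_J)=\lk(C_1,C_3)\,\lk(C_2,C_4).
\end{equation}

This identity is due to Taniyama and Yasuhara \cite{TY}. Here is a short proof. By \cite{PV}, the invariant $a_2$ of a based diagram is the sum of the products of signs over all pairs of crossings $p,q$ met in the order
\[
p\text{ (over)},\quad q\text{ (under)},\quad p\text{ (under)},\quad q\text{ (over)}.
\]
Take a diagram of the graph, based at the initial point of $\alpha_1$. If for some $i$ a pair of crossings involves neither edge of $C_i$, its contributions to the left side of \eqref{TY} cancel. In the surviving pairs the four passages lie on $C_1,C_2,C_3,C_4$ in turn. So $p$ is any crossing of $C_1$ over $C_3$, and $q$ is any crossing of $C_4$ over $C_2$. The factor $(-1)^{|J|}$ converts their signs to those given by the orientations of the cycles $C_i$. Summing over $p$ and $q$ gives \eqref{TY}.

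Now $\sigma$ reverses the orientation of $S^3$ and takes each $C_i$ to $-C_i$. Hence $\lk(C_1,C_3)=-\lk(C_1,C_3)=0$. The empty set and the full set each contribute $a_2(\gamma)$ to \eqref{TY}, since $a_2$ is unchanged by mirror reflection. The other fourteen terms therefore add up to $-2a_2(\gamma)\ne0$.
\end{proof}

Theorem \ref{D} needs three lemmas, in which $\gamma\subset S^3$ is a ground state. Call an open round ball $U$ \emph{inessential} in either of two cases:
\begin{itemize}
\item the closure of $U$ misses $\gamma$;
\item $\partial U$ meets $\gamma$ transversally in exactly two points, and the arc outside $U$ is knotted in the ball $S^3\setminus U$.
\end{itemize}
This is an open condition on $U$, and every point of $S^3$ lies in a small inessential ball. Since $\gamma$ is knotted, a transverse round sphere that meets it at most twice bounds an inessential ball on at least one side.

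\begin{lemma}\label{taut}
If a closed round ball $B$ lies in an inessential ball $U$, then $\gamma\cap B$ is connected or empty.
\end{lemma}

\begin{proof}
Use a Euclidean chart in which $U$ is bounded. Suppose that $\gamma\cap B$ is the disjoint union of two nonempty compact sets. Let $B'\subset B$ be a closed ball of least radius meeting both. Its interior is an empty ball, for if it contained a point of one set we could shrink $B'$ toward a point of the other. Choose two contacts of $B'$, and invert in $\partial B'$ the subarc of $\gamma\cap U$ between them. The new arc lies in $B'$, so the knotted arc outside $U$ is undisturbed. This flip is knotted, contrary to Lemma \ref{contact}.
\end{proof}

In the next lemma we use either the spherical metric or the Euclidean metric on the complement of a point $\infty\notin\gamma$. A closed round ball is \emph{convex} if it has radius less than $\pi/2$ in the first case, and if it is bounded in the second. A subarc of $\gamma$ is \emph{short} if it lies in a convex ball that is contained in an inessential ball. Its \emph{chord} is the geodesic segment joining its ends.

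\begin{lemma}\label{chord}
Take finitely many short arcs, no two of which have more than one point in common. Replacing them by their chords does not change the knot type.
\end{lemma}

\begin{proof}
Let $\alpha$ be a short arc with ends $x$ and $y$, lying in a convex ball inside the inessential ball $U$. Shrink the convex ball to a ball $B_\alpha$ having both $x$ and $y$ on its boundary. We claim that
\[
\gamma\cap B_\alpha=\alpha .
\]
By Lemma \ref{taut}, $\gamma\cap B_\alpha$ is a subarc of $\gamma\cap U$, so it contains $\alpha$. Suppose it contains another point $z$, say beyond $y$. The ball $B_\alpha$ is cut out of $S^3\subset\R^4$ by an affine inequality, and $x,y,z$ are affinely independent. A small change in the inequality gives a ball in $U$ that contains $x$ and $z$ but not $y$. This contradicts Lemma \ref{taut} and proves the claim.

The open chord of $\alpha$ lies in the interior of $B_\alpha$ and meets $\partial B_\alpha$ transversally at its ends. It therefore misses the rest of $\gamma$ and forms no cusp with it.

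Open chords of different arcs $\alpha,\beta$ are disjoint, as for the edges of a Delaunay triangulation. Write $B_\alpha=\{q_\alpha\le0\}$, where $q_\alpha(x)$ has the form $|x-a|^2-R^2$ in the Euclidean case and $1-\langle x,a\rangle$ in the spherical case. Then $q_\alpha-q_\beta$ is affine or linear, respectively. It is nonpositive at both ends of $\alpha$ and negative at one at least, so it is negative on the open chord of $\alpha$. In the same way it is positive on the open chord of $\beta$.

Subarcs of short arcs are short. We may therefore let each chord grow, keeping one end fixed and sliding the other along its arc. All the intermediate curves are simple and piecewise smooth without cusps, and they give an isotopy.
\end{proof}

The third lemma is a conformal analogue of the theorem that a knot has a nonempty second hull \cite{CKKS}.

\begin{lemma}\label{center}
After a M\"obius transformation, every inessential ball has spherical radius less than $\pi/2$.
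\end{lemma}

\begin{proof}
We first show that five inessential balls cannot cover $S^3$. If they did, we could shrink them slightly and discard redundant ones, obtaining a minimal cover by closed balls $B_1,\dots,B_k$ with $k\le5$. Each $B_i$ has inessential interior and lies in an inessential ball. Put $\infty$ at a point off $\gamma$ that belongs to $B_1$ only. Then $B_2,\dots,B_k$ are bounded. They cover the Euclidean ball $Q=\overline{S^3\setminus B_1}$, and each meets $\gamma$ in a connected set.

If $B_2,\dots,B_k$ cover $\gamma$, we can divide $\gamma$ into four short arcs. By Lemma \ref{chord} it is isotopic to a quadrilateral, which is impossible. Otherwise $\gamma\cap B_1$ is an arc contained in none of them. Each of them then meets the knotted arc $\gamma\cap Q$ in a connected set, so that arc can be divided into four short arcs. Their chords lie in $Q$. By Lemma \ref{chord} and cancellation, they form a knotted arc in $Q$. Put this arc in general position, prolong its first and last edges, and join them by a distant segment. We obtain a knotted pentagon, which is again impossible.

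Write each inessential ball as $U=S^3\cap\{\ell_U>0\}$, with $\ell_U$ affine on $\R^4$. Any five of the compact convex sets $\{|x|\le1,\ \ell_U(x)\le0\}$ have a common point, by what we have just shown. By Helly's theorem all of them contain some point $p$. We have $|p|<1$, because the inessential balls together cover $S^3$. M\"obius transformations extend to projective maps of the unit ball and act transitively on its interior, so we may take $p=0$. No inessential ball then has radius greater than $\pi/2$. By openness, none has radius equal to $\pi/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{D}]
As in \cite{FHW}, we compare the energy with an average of crossing numbers. The gain comes from discarding the crossings that Lemma \ref{chord} can remove.

Normalize $\gamma$ as in Lemma \ref{center}, and let $L$ be its spherical length. Every transverse great sphere meets $\gamma$ at least four times, since no hemisphere is inessential. Crofton's formula gives
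\begin{equation}\label{length}
L\ge4\pi .
\end{equation}
Let $X$ be the set of pairs $(s,t)$ for which no inessential ball contains both $\gamma(s)$ and $\gamma(t)$. It is closed and symmetric. Any two distinct points forming a pair outside $X$ are the ends of a short arc, in the spherical sense.

For almost every $o\in S^3$, projection along the great semicircles from $o$ to $-o$ gives a regular diagram of $\gamma$ on a 2-sphere. We claim that at least $c$ of its crossings belong to $X$. Among the families of disjoint short arcs, each joining the two points of a crossing, choose one of greatest total length. Replace these arcs by their chords, which project to points. By Lemma \ref{chord} we obtain a diagram of the same knot. Its crossings are the old crossings with both points outside the chosen arcs. If one of these did not belong to $X$, its short arc would contain every chosen arc that it meets, and exchanging them for it would increase the total length. This proves the claim.

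Let $d=d(s,t)$ be the spherical distance from $\gamma(s)$ to $\gamma(t)$, with partial derivatives $d_s,d_t$. The pair $(s,t)$ is a crossing, with $\gamma(s)$ nearer to $o$, exactly when
\[
o=\frac{\sin(u+d)\,\gamma(s)-\sin u\,\gamma(t)}{\sin d}\qquad\text{for some }u\in(0,\pi-d).
\]
The Jacobian of the map $(s,t,u)\mapsto o$ is
\[
\frac{\sin u\,\sin(u+d)}{\sin^2d}\,\bigl|\gamma'(s)^\perp\wedge\gamma'(t)^\perp\bigr| ,
\]
where $\perp$ denotes the component orthogonal to $\gamma(s)$ and $\gamma(t)$. The two vectors have squared lengths $1-d_s^2$ and $1-d_t^2$, and the norm of their wedge product is at most the mean of these numbers. Integrate in $u$, divide by the volume $2\pi^2$ of $S^3$, and use the symmetry of $X$. The area formula gives
\[
c\le\frac1{4\pi^2}\iint_X\frac{(\pi-d)\cos d+\sin d}{\sin^2d}\,(1-d_t^2)\,ds\,dt .
\]
(This is the kernel of the spherical linking integral \cite{DG}.)

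Put $x=\cos d$. The numerator equals $\frac\pi2x+f(x)$, where $f(x)=x\arcsin x+\sqrt{1-x^2}$. Since $f'=\arcsin$, the function $f$ is a power series in $x^2$ with nonnegative coefficients, and so is convex in $x^2$. Therefore
\[
f(x)\le1+\Bigl(\frac\pi2-1\Bigr)x^2\le\frac\pi3+\frac\pi6x^2 ,
\]
and the numerator is at most $\frac\pi6(1+x)(2+x)$. We conclude that
\begin{equation}\label{cross}
4\pi c\le\iint_Xw(d)\,(1-d_t^2)\,ds\,dt,\qquad\text{where}\quad w(d)=\frac1{2-2\cos d}-\frac16>0 .
\end{equation}

Define $g(s,t)=1-\frac9{10}(1-d_t^2)$ on $X$, and $g=1$ elsewhere. Then $g\ge\frac12|d_t|$ on $X$, and $g\ge|d_t|$ off $X$. Fix $s$, and let $\rho<\pi/2$ be a regular value of $d(s,\cdot)$. We claim that
\begin{equation}\label{two}
\sum_{t:\ d(s,t)=\rho}\frac{g(s,t)}{|d_t(s,t)|}\ \ge\ 2 .
\end{equation}
This is clear if the sum has at least four terms. Otherwise it has at most two, and the sphere of radius $\rho$ about $\gamma(s)$ bounds an inessential ball. By Lemma \ref{center}, that is the ball containing $\gamma(s)$. So there are exactly two terms. Both pairs $(s,t)$ lie outside $X$, because a slightly larger ball is still inessential. This proves \eqref{two}.

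Since $d(s,t)\le|s-t|$, the coarea formula and \eqref{two} give
\[
\int_{|t-s|\ge\eps}w(d)\,g\,dt\ \ge\ 2\int_\eps^{\pi/2}w(\rho)\,d\rho=\frac2\eps-1-\frac\pi6+O(\eps).
\]
Integrate in $s$ and add $\frac9{10}$ times \eqref{cross}:
\[
\iint_{|s-t|\ge\eps}w(d)\,ds\,dt\ \ge\ \frac{2L}\eps-\Bigl(1+\frac\pi6\Bigr)L+\frac{18\pi}5\,c+o(1).
\]
The first term of the energy integrand is $w(d)+\frac16$. The second term has integral $2L/\eps-4$ over the same region. Letting $\eps\to0$ and using \eqref{length}, we find
\[
E(\gamma)-4\ \ge\ \frac{18\pi}5\,c+\frac{L(L-\pi-6)}6\ \ge\ \frac{18\pi}5\,c+2\pi(\pi-2).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{E}]
The argument adapts the analysis of pull-tight in \cite{FHW}; see also \cite{BGRM}. It has four steps.

\emph{Cells.} A \emph{cell} of a simple closed curve $\gamma$ is a piecewise smooth ball $Q\subset\R^3$ that meets $\gamma$ in one arc, with only its ends on $\partial Q$. Call $Q$ \emph{knotted} if $\pi_1(Q\setminus\gamma)$ is not cyclic. The group $\pi_1(\partial Q\setminus\gamma)=\Z$ is generated by a meridian. By van Kampen's theorem, $\pi_1(Q\setminus\gamma)$ embeds in the knot group. For the same reason, the arc in an unknotted cell can be replaced by a standard trivial arc without changing the knot group. If $\gamma$ is tame, all sufficiently small cells are unknotted.

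\emph{Polygons.} Let $\gamma$ have length $1$ and satisfy the inequality in (ii). Fix $\eta>0$, small in terms of $\Lambda$, and let $r\le\eta/2$ be a power of $\frac12$. Say that $\gamma$ is \emph{straight at scale $r$} if
\begin{equation}\label{straight}
|\gamma(s)-\gamma(t)|\ge(1-\eta)|s-t|
\end{equation}
whenever $\eta r\le|s-t|\le r/\eta$. In that case the polygon $P_r(\gamma)$ with vertices $\gamma(jr)$ has small exterior angles, and its $r/10$-neighborhood is a solid torus with core $P_r(\gamma)$. The curve stays within $r/100$ of the linearly parametrized polygon, so it runs once around this solid torus. If $\gamma$ is also straight at scale $r/2$, linear interpolation is an isotopy from $P_r(\gamma)$ to $P_{r/2}(\gamma)$.

On $[jr,(j+1)r]$, the coordinate of $\gamma$ along the corresponding edge is $1$-Lipschitz and increases by at least $(1-\eta)r$. The values that it takes more than once therefore have measure at most $\eta r$. So some cross-sectional disk of the solid torus, over the middle third of the edge, meets $\gamma$ exactly once. These disks cut the solid torus into cells of diameter less than $2r$. If all these cells are unknotted, $\gamma$ and $P_r(\gamma)$ have isomorphic groups.

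Suppose that a $1$-Lipschitz curve violates \eqref{straight} at $(s,t)$. It then violates \eqref{straight}, with $\eta/2$ in place of $\eta$, at all pairs whose coordinates are within $\eta|s-t|/8$ of $s$ and $t$. These pairs contribute to the integral \eqref{energy} at least a positive amount depending only on $\eta$. Hence:
\begin{itemize}
\item[($*$)] If the part of \eqref{energy} near the diagonal is small enough, then \eqref{straight} holds for all pairs in a smaller neighborhood of the diagonal.
\end{itemize}
In particular, a curve of finite energy is straight at all small scales, and for small $r$ it has the group of $P_r(\gamma)$.

\emph{Normalization.} Each $\gamma_n$ has a small unknotted cell. Sending a point of that cell to infinity turns its complement into a knotted cell. After a similarity, we may assume that the infimum of the diameters of knotted cells is $1$, and that some knotted cell $Q_n$ lies in $\{|x|\le2\}$. The diameter of $\gamma_n$ is at least $\frac12$. Otherwise a radial compression fixing $\gamma_n$ would take $Q_n$ to a knotted cell of diameter less than $1$.

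By (ii), the length of $\gamma_n$ in $\{|x|\le5\}$ is bounded. So there are points $a_n$ with $3\le|a_n|\le4$ whose distances from $\gamma_n$ are bounded below. Apply the inversion $x\mapsto(x-a_n)/|x-a_n|^2$. The diameters of the images, and by (ii) their lengths, are bounded above and below. Rescale about the origin to length $1$, and keep the names $\gamma_n$ and $Q_n$. There are now $\rho>0$ and $r_1>0$, independent of $n$, with two properties. The cell $Q_n$ misses the ball $\{|x|\le\rho\}$. Every knotted cell of diameter less than $r_1$ lies in that ball, because the inverse transformations are uniformly Lipschitz outside $\{|x|\le\rho/2\}$.

\emph{The limit.} Pass to a subsequence converging uniformly to a $1$-Lipschitz curve $\gamma$, which is simple by (ii). By Fatou's lemma, the integral \eqref{energy} for $\gamma$ is at most $m$. Applying ($*$) for every $\eta$ shows that $\gamma$ is parametrized by arc length. So $E(\gamma)\le m$.

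Fix a small $r<r_1/2$. For large $n$ the curve $\gamma_n$ is straight at scale $r$, and $P_r(\gamma_n)$ is isotopic to $P_r(\gamma)$. Among the cells constructed above for $\gamma_n$, the knotted ones miss $Q_n$. Replace the arcs in them by trivial arcs. The new curve has the group of $P_r(\gamma)$, and it still has the knotted cell $Q_n$. So $P_r(\gamma)$ is knotted, and by (iv) so is $\gamma$. Thus $\gamma$ is a ground state.

It follows that $E(\gamma_n)\to E(\gamma)$. The integrands in \eqref{energy} are nonnegative and converge pointwise, so they converge in $L^1$. By ($*$) there is an $r_0$ such that $\gamma$, and $\gamma_n$ for all large $n$, are straight at every scale $r\le r_0$. For each of these curves the polygons $P_r$ with $r\le r_0$ are then mutually isotopic. Hence $\gamma_n$ has the group of $P_{r_0}(\gamma_n)$, and $\gamma$ has the group of $P_{r_0}(\gamma)$. These two polygons are isotopic for large $n$.
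\end{proof}

\begin{proof}[Proof of the Reflection Property]
If $\gamma$ lies on the sphere there is nothing to prove. Otherwise, by (i), we may take the empty ball to be $\{z<0\}$, with $\gamma\subset\R^3$. The inversion $\sigma$ is then reflection in the plane $z=0$. The curve is tangent to this plane at each contact, so a flip is $C^1$ and has the same arc length parameter. Distances between two reflected points, or two unreflected points, do not change. For the remaining pairs,
\[
|x-\sigma y|^2=|x-y|^2+4z(x)z(y)\ge|x-y|^2 .
\]
So the flip is simple, and the integrand in \eqref{energy} nowhere increases. If there are only finitely many contacts, it decreases on a set of positive measure.
\end{proof}

\begin{thebibliography}{BFHW}

\bibitem[AMN]{AMN} I. Agol, F. C. Marques and A. Neves, \emph{Min-max theory and the energy of links}, J. Amer. Math. Soc. \textbf{29} (2016), 561--578.

\bibitem[BGRM]{BGRM} S. Blatt, A. Gilsbach, P. Reiter and H. von der Mosel, \emph{Stability of knot equivalence at low regularity, and symmetric critical knots for the M\"obius energy}, arXiv:2512.02998.

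\bibitem[BRS]{BRS} S. Blatt, P. Reiter and A. Schikorra, \emph{Harmonic analysis meets critical knots. Critical points of the M\"obius energy are smooth}, Trans. Amer. Math. Soc. \textbf{368} (2016), 6391--6438.

\bibitem[BFHW]{BFHW} S. Bryson, M. H. Freedman, Z.-X. He and Z. Wang, \emph{M\"obius invariance of knot energy}, Bull. Amer. Math. Soc. (N.S.) \textbf{28} (1993), 99--103.

\bibitem[BZ]{BZ} G. Burde and H. Zieschang, \emph{Knots}, 2nd ed., de Gruyter, Berlin, 2003.

\bibitem[CKKS]{CKKS} J. Cantarella, G. Kuperberg, R. B. Kusner and J. M. Sullivan, \emph{The second hull of a knotted curve}, Amer. J. Math. \textbf{125} (2003), 1335--1348.

\bibitem[DG]{DG} D. DeTurck and H. Gluck, \emph{Electrodynamics and the Gauss linking integral on the 3-sphere and in hyperbolic 3-space}, J. Math. Phys. \textbf{49} (2008), 023504.

\bibitem[FHW]{FHW} M. H. Freedman, Z.-X. He and Z. Wang, \emph{M\"obius energy of knots and unknots}, Ann. of Math. (2) \textbf{139} (1994), 1--50.

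\bibitem[H1]{H1} Z.-X. He, \emph{The Euler--Lagrange equation and heat flow for the M\"obius energy}, Comm. Pure Appl. Math. \textbf{53} (2000), 399--431.

\bibitem[H2]{H2} Z.-X. He, \emph{On the minimizers of the M\"obius cross energy of links}, Experiment. Math. \textbf{11} (2002), 243--248.

\bibitem[KK]{KK} D. Kim and R. Kusner, \emph{Torus knots extremizing the M\"obius energy}, Experiment. Math. \textbf{2} (1993), 1--9.

\bibitem[KS]{KS} R. B. Kusner and J. M. Sullivan, \emph{M\"obius energies for knots and links, surfaces and submanifolds}, Geometric Topology (Athens, GA, 1993), Amer. Math. Soc., Providence, 1997, pp. 570--604.

\bibitem[MW]{MW} D. Martino and Y. Wang, \emph{Comparing the M\"obius and the Loewner energy of a Jordan curve}, arXiv:2611.41436.

\bibitem[M]{M} S. Matveev, \emph{Algorithmic topology and classification of 3-manifolds}, 2nd ed., Springer, Berlin, 2007.

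\bibitem[O]{O} J. O'Hara, \emph{Energy of a knot}, Topology \textbf{30} (1991), 241--247.

\bibitem[PV]{PV} M. Polyak and O. Viro, \emph{On the Casson knot invariant}, J. Knot Theory Ramifications \textbf{10} (2001), 711--738.

\bibitem[TY]{TY} K. Taniyama and A. Yasuhara, \emph{Realization of knots and links in a spatial graph}, Topology Appl. \textbf{112} (2001), 87--109.

\end{thebibliography}

\end{document}
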